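\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\wt}{wt}

\title{The sharp bound for the singularity probability\\ of a matrix with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an $n\times n$ matrix with independent real entries, none of which takes any
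value with probability greater than a fixed $\alpha\in(0,1)$. We show that the supremum of
$\pr(\det M=0)$ over all such matrices is
$$(2+o(1))\,n^2\alpha^n\quad\text{if }1/\alpha\in\N,\qquad\qquad
(2+o(1))\,n\,\alpha^n\quad\text{otherwise}.$$
For complex entries and $\alpha=1/k$ the constant $2$ becomes $k$. Moreover, outside an
event of probability $o(n\alpha^n)$, the matrix is singular only if it has a zero row or
column, or two proportional rows or columns. The entries may have different distributions,
and nothing is assumed about their supports or moments.
\end{abstract}

\section{Introduction}

For a complex random variable $X$ we measure concentration by the largest atom,
$$\QQ(X)=\sup_{z\in\CC}\pr(X=z).$$
Let $M=(X_{ij})$ be an $n\times n$ matrix whose entries are independent and satisfy
$\QQ(X_{ij})\le\alpha$. How likely can $M$ be to be singular? The corresponding extremal
problem for sums, with concentration measured on intervals, was solved by Leader and
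Radcliffe \cite{LR} for $1/\alpha\in\N$ and by Ju\v skevi\v cius \cite{J} for all $\alpha$.

Most work on singularity concerns identically distributed entries. Koml\'os \cite{Kom}
proved that a Bernoulli matrix is singular with probability $o(1)$. For random signs, Kahn,
Koml\'os and Szemer\'edi \cite{KKS} gave an exponential bound. It was improved in
\cite{TV,BVW}, and Tikhomirov \cite{Tik} found the correct rate $(1/2+o(1))^n$. The finer
folklore conjecture is that singularity is asymptotically always caused by one or two rows
or columns. For a fixed finitely supported real distribution this was proved by Jain, Sah
and Sawhney \cite{JSS} in the non-uniform case. The uniform case, which includes random
signs, was treated recently by Hu, Song and Wu \cite{HSW}.

These sharp results are proved through estimates for the least singular value, and such
estimates cannot follow from a bound on the atoms alone. For entries with different
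distributions, Bruneau and Germinet \cite{BG} obtained the bound $O(n^{-1/2})$ by means of
Bernoulli decompositions. The strongest bounds in the literature under our hypothesis are
the following \cite[Theorem 1.4 and Corollary 1.2]{BVW}.

\begin{theorem}[Bourgain--Vu--Wood]
Let the entries of $M$ be independent and discrete, with $\QQ(X_{ij})\le\alpha<1$. Then
$\pr(\det M=0)\le e^{-cn}$ for some $c=c(\alpha)>0$ and all large $n$. If all entries take
values in one set of bounded size, then $\pr(\det M=0)\le(\sqrt{\alpha}+o(1))^n$.
\end{theorem}

For real entries, Hunter, Kwan and Sauermann \cite{HKS} gave another proof of the first
statement, and Polavarapu \cite{Pol} proved exponential bounds for higher corank.

Our aim is to solve the extremal problem up to a factor $1+o(1)$. Call a matrix
\textbf{degenerate} if it has a zero row, a zero column, two proportional rows or two
proportional columns. Throughout, $\alpha\in(0,1)$ is fixed. Unless stated otherwise, the
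constants $c>0$ and those implied by $O(\cdot)$ depend only on $\alpha$.

\begin{theorem}\label{main}
Let $M$ be an $n\times n$ matrix, $n\ge2$, with independent complex entries such that
$\QQ(X_{ij})\le\alpha$. If $1/\alpha\in\N$, then
$$\pr(\det M=0\text{ and $M$ is not degenerate})
=O\Big(\frac{n}{\sqrt{\log n}}\,\alpha^n\Big).$$
If $1/\alpha\notin\N$, then
$$\pr(\det M=0\text{ and $M$ has no zero row or column})=O(e^{-cn}\alpha^n).$$
\end{theorem}

Write $p_n^{\R}(\alpha)$ and $p_n^{\CC}(\alpha)$ for the supremum of $\pr(\det M=0)$ over
all real, respectively complex, matrices as in Theorem \ref{main}.

\begin{corollary}\label{sup}
For every integer $k\ge2$ we have, as $n\to\infty$,
$$p_n^{\R}(1/k)=(2+o(1))\,n^2k^{-n},\qquad p_n^{\CC}(1/k)=(k+o(1))\,n^2k^{-n}.$$
If $1/\alpha\notin\N$, then $p_n^{\R}(\alpha)$ and $p_n^{\CC}(\alpha)$ both equal
$(2+O(e^{-cn}))\,n\alpha^n$.
\end{corollary}

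For $\alpha=1/k$ the real supremum is attained asymptotically by entries uniform on the
progression $\{-k+1,-k+3,\ldots,k-1\}$, which is also extremal for sums \cite{LR,J}. In the
complex case the $k$-th roots of unity take its place. For the other values of $\alpha$ it
is enough that each entry vanishes with probability $\alpha$.

The error in Theorem \ref{main} is $o(n\alpha^n)$, so for uniform entries it also
determines the second term of the asymptotics. For real $S$ the leading term below is the
case treated in \cite{HSW}.

\begin{corollary}\label{iid}
Let the entries of $M$ be independent and uniform on a set $S\subset\CC$ of size $k\ge2$,
and let $g$ be the number of $\lambda\in\CC$ with $\lambda S=S$. Then
$$\pr(\det M=0)=\Big(g\,n(n-1)+2n\,\mathbf 1_{\{0\in S\}}
+O\big(n/\sqrt{\log n}\big)\Big)k^{-n}.$$
\end{corollary}

\noindent\textbf{Remark.} Our hypothesis survives shifting and rescaling each entry
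separately. Thus if $\varepsilon_{ij}$ are independent random signs, then for arbitrary
complex numbers $a_{ij}$ and $b_{ij}\ne0$ the matrix $(a_{ij}+b_{ij}\varepsilon_{ij})$ is
singular with probability at most $(2+o(1))n^22^{-n}$.

\medskip
Section 2 describes the plan of the proof, and Sections 3--8 carry it out. The corollaries
are deduced in Section 9, which ends with a conjecture. One routine sampling estimate is
proved in the Appendix.

\section{Outline of the proof of the main theorem}

There are five steps.
\begin{enumerate}
\item By the representation lemma of \cite{J}, each entry is a mixture of uniform
distributions on $\lfloor1/\alpha\rfloor$ or $\lfloor1/\alpha\rfloor+1$ points. After
conditioning, each row is uniform on a product of small sets.
\item Minimal dependencies among at least three rows, but not too many, are shown to be
negligible.
\item The vectors $v$ whose scalar product with a row has a large atom are covered
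economically by linear subspaces. Hence such vectors are very unlikely to be null vectors.
This controls the remaining dependencies up to a factor $B=\exp(O(n/\sqrt{\log n}))$.
\item If $1/\alpha\in\N$, we project three rows to a plane along all the others.
Singularity becomes collinearity, and the Szemer\'edi--Trotter theorem replaces $B$ by
$\log B$.
\item If $1/\alpha\notin\N$, two different sizes occur in the first step. Almost every row
is then uniform on exponentially more than $\alpha^{-n}$ points, which absorbs $B$.
\end{enumerate}

The second step is the classical argument of Koml\'os and Odlyzko; see \cite{KKS,Odl}. The
third plays the part of Tikhomirov's inversion of randomness \cite{Tik} and of the counting
inverse theorem of \cite{FJLS}, but it needs neither nets nor reduction modulo a prime. It
borrows from \cite{KKS} the idea of spanning a hyperplane by auxiliary vectors that fall
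into it more often than the rows do.

We fix the following notation:
$$k=\lfloor1/\alpha\rfloor,\qquad q=k+1,\qquad
\delta=\frac{\log(1/\alpha)}{2\log q}\in\Big(0,\frac12\Big).$$
We may and do assume that $n$ is large. Orthogonality refers to the bilinear form
$x\cdot v=\sum_jx_jv_j$. A \textbf{box} is a product $\Omega=A_1\times\cdots\times A_n$ of
subsets of $\CC$ with $1\le|A_j|\le q$. The coordinate $j$ is \textbf{active} if
$|A_j|\ge2$. For $X$ uniform on $\Omega$ we put $\rho_\Omega(v)=\QQ(X\cdot v)$. An affine
subspace of dimension $m$ projects injectively onto some $m$ coordinates, so it contains at
most $q^m$ points of a box.

\section{The representation lemma}

The next statement is \cite[Lemma 3.1]{J} for atoms in place of intervals. The proof is the
one given there, written with quantiles so that no discretization is needed.

\begin{lemma}\label{repr}
Let $X$ be a complex random variable with $\QQ(X)\le\alpha$, and let
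$\tau=k(k+1)\alpha-k$. There is a random set $A\subset\CC$ such that a uniformly chosen
element of $A$ has the distribution of $X$, and
$$\pr(|A|=k)=\tau,\qquad\pr(|A|=k+1)=1-\tau,\qquad\E\,|A|^{-1}=\alpha.$$
In particular, $|A|$ is almost surely constant if and only if $1/\alpha\in\N$.
\end{lemma}

\begin{proof}
Using a Borel isomorphism between $\CC$ and $\R$, we may assume that $X$ is real. Let
$\varphi\colon(0,1)\to\R$ be its quantile function. For $t\in(0,\alpha)$ let $A_t$ be the
list of the values $\varphi(t+l\alpha)$ over integers $l\ge0$ with $t+l\alpha<1$. Its
length $\kappa(t)$ is $k+1$ if $t<1-k\alpha$ and $k$ otherwise. The level sets of $\varphi$
are intervals of length at most $\alpha$, so the list has no repetitions, except for
finitely many $t$. For bounded Borel $f$,
$$\int_0^\alpha\sum_{a\in A_t}f(a)\,dt=\int_0^1f(\varphi(t))\,dt=\E f(X).$$
Thus $\kappa$ is a probability density on $(0,\alpha)$, and we take $A=A_t$ with $t$ drawn
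from it. Then $\pr(|A|=k)=k(\alpha-(1-k\alpha))=\tau$ and
$\E|A|^{-1}=\int_0^\alpha dt=\alpha$.
\end{proof}

We shall also use the Kolmogorov--Rogozin inequality \cite{Rog}. Put
$\QQ_h(\xi)=\sup_x\pr(\xi\in(x,x+h])$. For independent real $\xi_i$ and $h>0$ it states
that, with an absolute constant $C_0$,
\begin{equation}\label{KR}
\QQ_h\Big(\sum_i\xi_i\Big)\le C_0\Big(\sum_i(1-\QQ_h(\xi_i))\Big)^{-1/2}.
\end{equation}
Let $\theta_a=\theta_a(\alpha)$ be the supremum of $\QQ(X_1+\cdots+X_a)$ over independent
complex $X_i$ with $\QQ(X_i)\le\alpha$. This quantity is non-increasing in $a$.

\begin{lemma}\label{theta}
We have $\theta_a=O(a^{-1/2})$ and $\theta_3<\alpha$. If $1/\alpha\notin\N$, then
$\theta_2<\alpha$.
\end{lemma}

\begin{proof}
Condition on independent sets $A_1,\ldots,A_a$ given by Lemma \ref{repr}, and let $b$ of
them have at least two points. Project onto a generic real line and apply \eqref{KR} with
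$h$ small. This shows that every atom of the sum has conditional probability
$O((1+b)^{-1/2})$. The variable $b$ is binomial with a success probability
$p=p(\alpha)>0$, so $\E(1+b)^{-1}\le1/(ap)$. The first claim follows by Jensen's
inequality.

Next, $\theta_2\le\E\min(|A_1|^{-1},|A_2|^{-1})$. The right side depends only on $\alpha$,
and it is less than $\alpha$ if $1/\alpha\notin\N$. If $\alpha=1/k$, then
$|A_2+A_3|\ge2k-1>|A_1|$. So for any $z$ some pair in $A_2\times A_3$ cannot be completed
to a triple with sum $z$. Hence $\theta_3\le(k^2-1)/k^3$.
\end{proof}

\section{Dependencies of moderate size}

A \textbf{circuit} is a minimal linearly dependent family of vectors. Let $a_0=3$ if
$1/\alpha\in\N$, and $a_0=2$ otherwise.

\begin{lemma}\label{circ}
Consider a matrix with at most $n$ rows and exactly $n$ columns, whose entries are
independent with $\QQ\le\alpha$. The probability that its rows contain a circuit of size
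between $a_0$ and $(1-\delta)n$ is $O(e^{-cn}\alpha^n)$.
\end{lemma}

\begin{proof}
Suppose that $a$ given rows form a circuit. Then some $a-1$ columns of the corresponding
submatrix have rank $a-1$. They determine the relation between the rows up to a scalar, and
all its coefficients are non-zero. Given these columns, the other $n-a+1$ columns satisfy
the relation independently, each with probability at most $\theta_a$. So a circuit of size
$a$ exists with probability at most
$$\binom na\binom n{a-1}\theta_a^{\,n-a+1}.$$
By Lemma \ref{theta} we have $\theta_{a_0}<\alpha$, and there is a constant $a_1\ge a_0$
with $4\theta_{a_1}^{\delta}\le\alpha^2$. The last display is at most
$n^{2a_1}\theta_{a_0}^{\,n-a_1}$ for $a_0\le a\le a_1$, and at most $\alpha^{2n}$ for
$a_1<a\le(1-\delta)n$. Now sum over $a$.
\end{proof}

\section{A covering lemma for vectors of large concentration}

A \textbf{cover} of a set $\VV\subset\CC^n$ is a finite family of linear subspaces $E$ with
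weights $\wt(E)\ge0$ such that $\sum_{E\ni v}\wt(E)\ge1$ for all $v\in\VV$. Given
$\rho>0$, its \textbf{cost} is
$$\sum_E\wt(E)\rho^{\codim E}.$$
Covers of several sets add up to a cover of their union.

Our covers come from double counting. Suppose that a subspace of codimension $m$ is attached
to each element of a finite set $\TT$. Suppose also that each $v\in\VV$ lies in at least $H$
of these subspaces, counted with multiplicity. Giving each the weight $1/H$, we obtain a
cover of cost
\begin{equation}\label{cost}
|\TT|\rho^m/H.
\end{equation}

Call $v$ \textbf{spread} for a box if $v_j\ne0$ for at least $\delta n$ active coordinates
$j$.

\begin{lemma}\label{cover}
For every $K>0$ there is $C=C(\alpha,K)$ such that the following holds for large $n$. Let
$\Omega\subset\CC^n$ be a box, and let $\rho\le1$ satisfy
$\rho|\Omega|\ge\exp(Cn/\sqrt{\log n})$. Then the set $\VV$ of spread vectors $v$ with
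$\rho_\Omega(v)\ge\rho$ has a cover of cost at most $e^{-Kn}$.
\end{lemma}

The proof uses the following estimate, which is established in the Appendix.

\begin{lemma}\label{slab}
Let $\Omega'\subset\CC^J$ be finite, and let $E\subset\CC^J$ be a subspace of dimension
$d$. Fix $x_0\in\Omega'$, $u>0$ and $0<\gamma\le1/3$. For $w\in E$ put
$$\Sigma(w,x_0)=\{y\in\Omega':|\re((y-x_0)\cdot w)|\le u\}.$$
The probability that $r\ge1$ independent uniform points of $\Omega'$ lie in a common set
$\Sigma(w,x_0)$ of size at most $\gamma|\Omega'|$ does not exceed
$2(4\lceil r/\gamma\rceil+1)^{2d}(3\gamma)^r$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cover}]
Inactive coordinates do not affect membership in $\VV$, and our subspaces will not restrict
them. We therefore delete them. There remain at most $n$ coordinates, all active. Let $D$
be a large constant and set
$$u=\lceil\sqrt{\log n}\,\rceil,\qquad L=2^{u-2},\qquad
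r=\lceil Dn/\log n\rceil,\qquad s=2ru.$$
Choose $C$ in terms of $D$ so that $\rho|\Omega|\ge2q^{2s}$. Note that $\rho^{-1}\le q^n$.

We shall split $\VV$ into $e^{O(n)}$ classes and cover each at cost
\begin{equation}\label{goal}
e^{O(n)}n^{-r/400}.
\end{equation}
The implied constants do not depend on $D$, provided that $n$ is large in terms of $D$.
Since $n^{-r}\le e^{-Dn}$, the lemma follows on taking $D$ large.

\medskip\noindent\emph{Splitting the coordinates.}
Let $v\in\VV$, and let $\Delta_j$ be the diameter of the set $\re(v_jA_j)$. We are free to
multiply $v$ by a non-zero scalar. After a rotation, $\Delta_j>0$ whenever $v_j\ne0$. After
a dilation, the $\lceil\delta n/2\rceil$-th largest $\Delta_j$ equals $1$. Since $s=o(n)$,
we can partition the coordinates into sets $I$ and $J$ so that
\begin{equation}\label{IJ}
|I|=s,\qquad\Delta_j\le1\text{ for all }j\in I,\qquad
\Delta_j\ge1\text{ for at least }\delta n/2\text{ indices }j\in J.
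\end{equation}
Write $\Omega=\Omega_J\times\Omega_I$ and $v=(v_J,v_I)$, and put
$b=\rho|\Omega_J|/2\ge q^s$.

\medskip\noindent\emph{Spanning a level set.}
Let $G$ be a largest level set of the function $y\mapsto y\cdot v_J$ on $\Omega_J$.
Averaging over $\Omega_I$ gives $|G|\ge2b$. Choose points $y_0,y_1,\ldots$ of $G$, each
uniformly among those outside the affine hull of the earlier ones. Stop as soon as the hull
contains at least half of $G$.

The outcome $(y_0,\ldots,y_m)$ is affinely independent, and its hull contains at least
$q^s$ points of $\Omega_J$. Call a tuple with these two properties \textbf{rich}. A rich
tuple has $s\le m\le n$. At every step there are at least $|G|/2$ choices, and some value
of $m$ occurs with probability at least $1/n$. For this value,
\begin{equation}\label{rich}
G\text{ contains at least }n^{-1}(|G|/2)^{m+1}\text{ rich tuples }(y_0,\ldots,y_m).
\end{equation}
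For each of them $v$ satisfies the $m$ independent linear equations
\begin{equation}\label{first}
(y_l-y_0)\cdot v_J=0,\qquad1\le l\le m.
\end{equation}
We classify the vectors $v$ by $I$, by $m$, and by which of the following cases occurs.

\medskip\noindent\emph{Case 1: $|G|\ge2Lb$.}
Let $\TT$ consist of all rich $(m+1)$-tuples in $\Omega_J$, with the subspaces defined by
\eqref{first}. By \eqref{cost} and \eqref{rich} the cost is at most
$$n|\Omega_J|^{m+1}\rho^m(Lb)^{-m-1}=n\rho^{-1}(2/L)^{m+1}\le e^{O(n)}L^{-s}.$$
As $L^s=2^{2ru(u-2)}\ge n^r$ for large $n$, this gives \eqref{goal}.

\medskip\noindent\emph{Case 2: $|J|-m\ge r/100$.}
We use the same $\TT$ and show that it is small, following Odlyzko \cite{Odl}. Given a rich
tuple, at most $(nq)^{\sqrt n}<q^s$ points of $\Omega_J$ are affine combinations of fewer
than $\sqrt n$ of its members. So some $y\in\Omega_J$ is an affine combination
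$\sum_lc_ly_l$ with at least $\sqrt n$ non-zero coefficients. There is also a set
$P\subset J$ of $m$ coordinates on which $y_0,\ldots,y_m$ remain affinely independent.

Fix $y$ and $P$, in at most $(2q)^n$ ways, and let $y_0,\ldots,y_m$ be independent and
uniform on $\Omega_J$. Their coordinates in $P$ determine the $c_l$. Given these
coordinates, the identity $y=\sum_lc_ly_l$ holds in the coordinates of $J\setminus P$
independently, each time with probability at most
$\theta_{\lceil\sqrt n\rceil}(1/2)=O(n^{-1/4})$. Therefore
$$|\TT|\le e^{O(n)}n^{-r/400}|\Omega_J|^{m+1}.$$
The cost is at most $n|\TT|\rho^mb^{-m-1}$, which gives \eqref{goal}.

\medskip\noindent\emph{Case 3: $|G|<2Lb$ and $|J|-m<r/100$.}
Here the equations \eqref{first} leave little freedom for $v_J$. We gain from $r$ further
equations that involve $v_I$.

Let $\zeta$ be a value taken by $x\cdot v$ at $\rho|\Omega|$ or more points $x\in\Omega$.
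For $z\in\Omega_I$ let $f(z)$ be the number of $y\in\Omega_J$ with $(y,z)\cdot v=\zeta$.
The mean of $f$ is at least $2b$, and $f\le|G|<2Lb$. Hence the set $Z=\{z:f(z)\ge b\}$
satisfies
$$|Z|\ge|\Omega_I|/(2L)=2^{1-u}|\Omega_I|.$$
Divide $I$ into $2r$ consecutive groups of $u$ coordinates. Say that $z\in Z$ is isolated
for a group if no other point of $Z$ agrees with $z$ outside that group. For each group at
most $2^{-u}|\Omega_I|\le|Z|/2$ points are isolated. So some $z_0\in Z$ is non-isolated for
at least $r$ groups.

We obtain $z_1,\ldots,z_r\in Z$ such that the differences $z_a-z_0$ are non-zero and are
supported in distinct groups, taken in increasing order. The sequence $(z_0,\ldots,z_r)$ is
determined by the two points $z_0$ and $z_0+\sum_a(z_a-z_0)$ of $\Omega_I$. There are thus
at most $q^{2n}$ possibilities, and we refine our classes by fixing this sequence.

There are at least $b^{r+1}$ tuples $(x_0,\ldots,x_r)$ in $\Omega_J$ with
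$(x_a,z_a)\cdot v=\zeta$ for all $a$. For each of them
\begin{equation}\label{second}
(x_a-x_0)\cdot v_J+(z_a-z_0)\cdot v_I=0,\qquad1\le a\le r.
\end{equation}
By \eqref{IJ} the real part of the second term is at most $u$ in absolute value. Therefore
$x_1,\ldots,x_r$ lie in the set $\Sigma(v_J,x_0)$ of Lemma \ref{slab}, with
$\Omega'=\Omega_J$.

This set is small. If $\Delta_j\ge1$ and $X_j$ is uniform on $A_j$, then
$\QQ_1(\re(v_jX_j))\le1-1/q$. So \eqref{KR} and \eqref{IJ} give
$$|\Sigma(v_J,x_0)|/|\Omega_J|=O(u/\sqrt n)\le\gamma:=n^{-2/5}.$$

Let $\TT$ be the set of all $(y_0,\ldots,y_m,x_0,\ldots,x_r)$ in $\Omega_J$ with the
following two properties. First, $(y_0,\ldots,y_m)$ is rich. Second, there is $w\in\CC^J$
orthogonal to all $y_l-y_0$ such that $\Sigma(w,x_0)$ contains $x_1,\ldots,x_r$ and has at
most $\gamma|\Omega_J|$ points. Given the $y_l$, the vector $w$ ranges over a subspace of
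dimension $|J|-m<r/100$. Since $4\lceil r/\gamma\rceil+1\le n^2$ and $3\gamma\le n^{-1/3}$,
Lemma \ref{slab} yields
$$|\TT|\le2n^{r/25-r/3}|\Omega_J|^{m+r+2}\le n^{-r/4}|\Omega_J|^{m+r+2}.$$

To each element of $\TT$ attach the subspace defined by \eqref{first} and \eqref{second}.
Its codimension is $m+r$, because the vectors $z_a-z_0$ are linearly independent. We have
shown that each $v$ in our class lies in at least $n^{-1}b^{m+1}b^{r+1}$ of these
subspaces. By \eqref{cost} the cost is at most
$$n\,2^{m+r+2}\rho^{-2}n^{-r/4},$$
which again gives \eqref{goal}.
\end{proof}

\section{The concentration of null vectors}

\begin{lemma}\label{null}
For all $K>0$ and $h\in\N$ there is $C=C(\alpha,K,h)$ such that the following holds for
large $n$, with $B=\exp(Cn/\sqrt{\log n})$. Let $R_1,\ldots,R_{n'}$, where $n'\le2n$, be
independent and uniform on boxes $\Omega_1,\ldots,\Omega_{n'}\subset\CC^n$ with at least
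$N\ge1$ points each. Call a vector spread if it is spread for all these boxes. Let
$T\subset\{1,\ldots,n'\}$ have at least $n-h$ elements.
\begin{enumerate}
\item[(i)] With probability at least $1-e^{-Kn}$, every spread vector $v$ orthogonal to all
$R_i$, $i\in T$, satisfies $\rho_{\Omega_i}(v)\le B/N$ for all $i\le n'$.
\item[(ii)] The probability that $R_1,\ldots,R_{n'}$ all lie in the span of
$\{R_i:i\in T\}$ and are orthogonal to a common spread vector is at most
$e^{-Kn}+(B/N)^{n'-|T|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $v$ violates (i). Then there are an index $i_0$ and a number
$\rho=2^lB/N\le1$, with an integer $l\ge0$, such that $\rho_{\Omega_{i_0}}(v)\ge\rho$ and
\begin{equation}\label{upper}
\rho_{\Omega_i}(v)\le2\rho\quad\text{for all }i.
\end{equation}
There are $O(n^2)$ pairs $(i_0,l)$. Fix one of them.

Let $E$ be a fixed subspace of codimension $m$. We claim that the probability that $E$
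contains a non-zero vector satisfying \eqref{upper} and orthogonal to all $R_i$, $i\in T$,
is at most
\begin{equation}\label{oneE}
8^n\rho^{m-h}\le(8q^h)^n\rho^m.
\end{equation}
This is trivial if $m\le h$. Otherwise, reveal the $R_i$, $i\in T$, one at a time, and keep
track of the subspace of $E$ orthogonal to those revealed so far. On the event in question
this subspace always contains a vector satisfying \eqref{upper}. Its dimension drops at
most $n-m$ times, so it stays unchanged in at least $m-h$ steps. Whenever the current
subspace contains a vector satisfying \eqref{upper}, the conditional probability that it
stays unchanged is at most $2\rho$. A union bound over the at most $4^n$ choices of $m-h$
steps proves the claim.

Now apply Lemma \ref{cover} to $\Omega_{i_0}$ and $\rho$, with $K'=K+1+\log(8q^h)$ in place
of $K$. If a violating vector with parameters $(i_0,l)$ exists, then the event just
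considered holds for subspaces of total weight at least $1$. By Markov's inequality and
\eqref{oneE}, this has probability at most $(8q^h)^ne^{-K'n}=e^{-(K+1)n}$. Summing over
$(i_0,l)$ proves (i).

For (ii), condition on values of $R_i$, $i\in T$, for which the conclusion of (i) holds. If
no spread vector is orthogonal to them, the event does not occur. Otherwise pick one. The
remaining rows must be orthogonal to it, and they are so independently, each with
probability at most $B/N$.
\end{proof}

From now on we use Lemma \ref{null} with $e^{-K}=\alpha^3$ and with $h$ depending only on
$\alpha$. Thus $\log B=O(n/\sqrt{\log n})$.

Call a vector in $\CC^n$ \textbf{full} if more than $(1-\delta)n$ of its coordinates are
non-zero. A box with at least $\alpha^{-n}$ points has at least $2\delta n$ active
coordinates, so every full vector is spread for it. Let $\FF$ be the event that $M$ is
singular and all its non-zero left and right null vectors are full.

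\section{The case $\alpha=\frac1k$ and a count of collinear triples}

In this section $\alpha=1/k$, and the entries of $M$ are independent and uniform on
arbitrary $k$-element sets. The rows $R_i$ are then uniform on boxes $\Omega_i$ with
$N=k^n$ points. We prove the following.

\begin{lemma}\label{integer}
Under these assumptions $\pr(\FF)=O(N^{-1}n/\sqrt{\log n})$.
\end{lemma}

We need the Szemer\'edi--Trotter theorem \cite{ST} over the complex numbers, due to T\'oth
\cite{Toth}; see also Zahl \cite{Zahl}. The projective form below follows from the affine
one by choosing a line at infinity that misses the points.

\begin{theorem}\label{szt}
Let $P$ be a finite set in the complex projective plane and let $t\ge2$. The number of lines
containing at least $t$ points of $P$ is $O(|P|^2/t^3+|P|/t)$, with an absolute implied
constant.
\end{theorem}

Let $W$ be the span of $R_4,\ldots,R_n$. We shall apply Theorem \ref{szt} to the images of
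$\Omega_1,\Omega_2,\Omega_3$ in the projective space of $\CC^n/W$, so we must first control
multiplicities. For $i\le3$, call $x\in\Omega_i\setminus W$ \textbf{exceptional} if
$W+\CC x$ contains a point of $\Omega_i\setminus W$ that is not proportional to $x$. Let
$\mathcal X_i$ be the event that $R_i,R_4,\ldots,R_n$ are linearly independent and $R_i$ is
exceptional.

\begin{lemma}\label{exc}
For $i=1,2,3$ we have $\pr(\mathcal X_i)=O(e^{-cn})$.
\end{lemma}

\begin{proof}
Let $R_i'$ be an independent copy of $R_i$. Given $\mathcal X_i$, with probability at least
$1/N$ the point $R_i'$ witnesses that $R_i$ is exceptional. In that case the
$(n-1)\times n$ matrix with rows $R_i',R_i,R_4,\ldots,R_n$ has rank $n-2$, so its rows
contain a unique circuit. This circuit contains $R_i'$. It contains $R_i$ because
$R_i'\notin W$, and it contains a third row because these two are not proportional.

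By Lemma \ref{circ}, a circuit of size between $3$ and $(1-\delta)n$ occurs with
probability $O(e^{-cn}/N)$. Suppose that the circuit is larger. The $n$ columns of the
matrix are independent and uniform on boxes in $\CC^{n-1}$ with $N/k$ points, all of whose
coordinates are active. They are orthogonal to the coefficient vector of the circuit, which
is spread. Since the rank is $n-2$, two of them lie in the span of the others. By Lemma
\ref{null}(ii) in dimension $n-1$, this has probability at most
$n^2(\alpha^{3(n-1)}+(kB/N)^2)=N^{-2+o(1)}$. Hence
$\pr(\mathcal X_i)/N\le O(e^{-cn}/N)+N^{-2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{integer}]
If $M$ has rank at most $n-2$, then some two rows lie in the span of the others. By Lemma
\ref{null}(ii), this part of $\FF$ has probability at most $N^{-2+o(1)}$.

On the rest of $\FF$ the left null vector is unique up to a scalar and has more than $n/2$
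non-zero coordinates. Its support therefore contains at least a tenth of all triples of
indices. By averaging and relabelling, it suffices to bound the probability of the event
$\FF'$ that $\FF$ holds, the rank is $n-1$, and this support contains $1$, $2$ and $3$. On
$\FF'$, deleting any one of the first three rows leaves linearly independent rows.

Let $\mathcal G$ be the event that every full vector $v$ orthogonal to $W$ satisfies
$\rho_{\Omega_i}(v)\le B/N$ for $i=1,2,3$. It depends only on $R_4,\ldots,R_n$, and by
Lemma \ref{null}(i) it fails with probability at most $N^{-3}$.

Consider $\FF'\cap\mathcal G\cap\mathcal X_1$, and reveal all rows except $R_2$. They decide
whether $\mathcal G\cap\mathcal X_1$ holds. On $\FF'$ they also determine, up to a scalar,
the right null vector, which is full. The row $R_2$ must be orthogonal to it. So by Lemma
\ref{exc},
$$\pr(\FF'\cap\mathcal G\cap\mathcal X_1)\le\pr(\mathcal X_1)\,B/N=O(1/N).$$
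The same holds for $\mathcal X_2$ and $\mathcal X_3$.

It remains to treat the case when none of $R_1,R_2,R_3$ is exceptional. Fix linearly
independent $R_4,\ldots,R_n$ satisfying $\mathcal G$. The projective space of $\CC^n/W$ is
then a plane. Let $P$ be the set of images in this plane of the non-exceptional points of
$\Omega_i\setminus W$, $i=1,2,3$. Clearly $|P|\le3N$. Non-exceptional points of $\Omega_i$
with the same image are proportional. By looking at one non-zero coordinate, we see that
there are at most $k$ of them.

On $\FF'$ the images of $R_1,R_2,R_3$ are three distinct points of $P$. They lie on the line
defined by the right null vector of $M$. This vector is full, so by $\mathcal G$ the line
contains at most $3B$ points of $P$. We count such ordered triples in the usual way (cf.\
\cite{ER}), grouping together the lines with at least $t$ and fewer than $2t$ points. By
Theorem \ref{szt} their number is at most
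$$\sum_{\substack{t=2,4,8,\ldots\\ t\le3B}}(2t)^3\cdot
O\Big(\frac{N^2}{t^3}+\frac Nt\Big)=O(N^2\log B+NB^2).$$
Each triple arises from at most $k^3$ of the $N^3$ equally likely values of
$(R_1,R_2,R_3)$. So the conditional probability is
$O(N^{-1}\log B+B^2N^{-2})=O(N^{-1}n/\sqrt{\log n})$.
\end{proof}

\section{Putting the pieces together}

Let $M$ be as in Theorem \ref{main}. In both parts of the theorem, the event to be bounded
is that $M$ is singular and has no circuit of fewer than $a_0$ rows or columns. Apply Lemma
\ref{circ} to $M$ and to its transpose. Outside an event of probability
$O(e^{-cn}\alpha^n)$, all circuits of such a matrix have more than $(1-\delta)n$ elements.
The support of a non-zero null vector contains a circuit, so $\FF$ then holds. It remains
to bound $\pr(\FF)$.

By Lemma \ref{repr} we may generate $M$ in two stages. First we choose independent sets
$A_{ij}$, and then we choose each $X_{ij}$ uniformly from $A_{ij}$. Given the sets, the rows
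are independent and uniform on the boxes $\Omega_i=\prod_jA_{ij}$.

If $\alpha=1/k$, then all the sets have $k$ elements. Lemma \ref{integer} bounds the
conditional probability of $\FF$ uniformly in the sets, and the first assertion follows.

Now let $1/\alpha\notin\N$. Then $|A_{ij}|$ is not constant and $\E|A_{ij}|^{-1}=\alpha$.
By Jensen's inequality,
$$\E\log|A_{ij}|=\log(1/\alpha)+2\eta$$
for some $\eta=\eta(\alpha)>0$. Call the $i$-th row \textbf{large} if
$|\Omega_i|\ge N:=e^{\eta n}\alpha^{-n}$. The rows fail to be large independently, and by
Hoeffding's inequality each does so with probability at most $e^{-cn}$. Hence there is a
constant $h$ such that, with probability at least $1-\alpha^{2n}$, fewer than $h$ rows are
not large. Condition on sets for which this is the case.

On $\FF$ there is a full left null vector. So some large row $R_i$ lies in the span of the
other $n-1$ rows, and those rows are orthogonal to a full vector. Fix $i$. Choose such a
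full vector $v$ as a function of the other $n-1$ rows, whenever one exists. Then $R_i$ must
be orthogonal to $v$. Apply Lemma \ref{null}(i) to the large rows, with $T$ indexing all of
them except $R_i$. It gives $\rho_{\Omega_i}(v)\le B/N$ outside an event of probability
$\alpha^{3n}$. Summing over $i$, we get
$$\pr(\FF)\le\alpha^{2n}+n(\alpha^{3n}+Be^{-\eta n}\alpha^n)=O(e^{-cn}\alpha^n).$$
This proves Theorem \ref{main}.\qed

\section{Proofs of the corollaries}

We first bound the probability that $M$ is degenerate when $\alpha=1/k$. Condition on the
sets $A_{ij}$, and suppose that each of them is preserved by at most $g$ scalars. Such a
scalar is determined by the image of one non-zero element, and it has modulus $1$. So we
may always take $g=k$, and for real sets we may take $g=2$.

If $R_1=\lambda R_2\ne0$, then $\lambda$ is a quotient of non-zero elements of $A_{1j}$ and
$A_{2j}$ for some $j$. This leaves at most $nk^2$ values. Let $e(\lambda)$ be the number of
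$j$ with $A_{1j}=\lambda A_{2j}$. Then
$$\pr(R_1=\lambda R_2)=\prod_j\frac{|A_{1j}\cap\lambda A_{2j}|}{k^2}
\le k^{-n}\Big(1-\frac1k\Big)^{n-e(\lambda)}.$$
Since $\sum_\lambda e(\lambda)\le gn$, at most $g$ values of $\lambda$ have
$e(\lambda)>gn/(g+1)$. The other values contribute $O(e^{-cn}k^{-n})$ in total. Summing over
pairs of rows and pairs of columns, we find that
\begin{equation}\label{deg}
\pr(M\text{ is degenerate})\le\pr(M\text{ has a zero row or column})
+\big(g\,n(n-1)+O(e^{-cn})\big)k^{-n}.
\end{equation}

For the lower bounds we use the standard inclusion--exclusion argument, as in \cite{HSW}.
Take $O(n^2)$ pairwise non-proportional non-zero vectors $a$, and consider the events
$a^{\mathsf T}M=0$ and $Ma=0$. Each is a linear system of rank $n$ in the entries, and any
two together have rank at least $2n-1$. A system of rank $m$ holds with probability at most
$\alpha^m$. By Bonferroni's inequality, $\pr(\det M=0)$ is therefore at least the sum of
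the probabilities of these events minus $O(n^4\alpha^{2n})$.

\begin{proof}[Proof of Corollary \ref{iid}]
The upper bound follows from Theorem \ref{main} and \eqref{deg}. For the lower bound take
the vectors $e_i-\lambda e_j$ with $i<j$ and $\lambda S=S$, where $e_1,\ldots,e_n$ is the
standard basis. If $0\in S$, take the vectors $e_i$ as well. This gives
$g\,n(n-1)+2n\mathbf 1_{\{0\in S\}}$ events, each of probability $k^{-n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sup}]
A zero row or column occurs with probability at most $2n\alpha^n$. The upper bounds now
follow from Theorem \ref{main}, together with \eqref{deg} when $\alpha=1/k$.

For $\alpha=1/k$ the lower bounds come from Corollary \ref{iid}. The set
$\{-k+1,-k+3,\ldots,k-1\}$ has $g=2$, and the set of $k$-th roots of unity has $g=k$. For
$1/\alpha\notin\N$, let each entry be $0$ with probability $\alpha$ and uniform on $[0,1]$
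otherwise, and use the vectors $e_1,\ldots,e_n$.
\end{proof}

We do not expect the first bound of Theorem \ref{main} to be of the right order. A set of
$N$ points on a cubic curve can span on the order of $N^2$ collinear triples, with at most
three points on each line. So the count in Section 7 cannot by itself give an error below
the order $\alpha^n$. We believe that the rows of a random matrix do not produce such
configurations.

\begin{conjecture}
Let $k\ge2$, and let $M$ have independent complex entries with $\QQ(X_{ij})\le1/k$. Then
$$\pr(\det M=0\text{ and $M$ is not degenerate})=O(e^{-cn}k^{-n}).$$
\end{conjecture}

\begin{thebibliography}{99}
\small
\bibitem{BVW} J. Bourgain, V. H. Vu and P. M. Wood, On the singularity probability of
discrete random matrices, \emph{J. Funct. Anal.} 258 (2010), 559--603.
\bibitem{BG} L. Bruneau and F. Germinet, On the singularity of random matrices with
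independent entries, \emph{Proc. Amer. Math. Soc.} 137 (2009), 787--792.
\bibitem{ER} G. Elekes and I. Z. Ruzsa, Few sums, many products, \emph{Studia Sci. Math.
Hungar.} 40 (2003), 301--308.
\bibitem{FJLS} A. Ferber, V. Jain, K. Luh and W. Samotij, On the counting problem in
inverse Littlewood--Offord theory, \emph{J. London Math. Soc.} 103 (2021), 1333--1362.
\bibitem{HSW} X. Hu, Z. Song and X. Wu, Sharp singularity asymptotics for discrete random
matrices, arXiv:2609.39463.
\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, Exponential anticoncentration of the
permanent, arXiv:2509.22577.
\bibitem{JSS} V. Jain, A. Sah and M. Sawhney, Singularity of discrete random matrices,
\emph{Geom. Funct. Anal.} 31 (2021), 1160--1218.
\bibitem{J} T. Ju\v skevi\v cius, The sharp form of the Kolmogorov--Rogozin inequality and
a conjecture of Leader--Radcliffe, arXiv:2201.09861.
\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, On the probability that a random
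$\pm1$-matrix is singular, \emph{J. Amer. Math. Soc.} 8 (1995), 223--240.
\bibitem{Kom} J. Koml\'os, On the determinant of $(0,1)$ matrices, \emph{Studia Sci. Math.
Hungar.} 2 (1967), 7--21.
\bibitem{LR} I. Leader and A. J. Radcliffe, Littlewood--Offord inequalities for random
variables, \emph{SIAM J. Discrete Math.} 7 (1994), 90--101.
\bibitem{Odl} A. M. Odlyzko, On subspaces spanned by random selections of $\pm1$ vectors,
\emph{J. Combin. Theory Ser. A} 47 (1988), 124--133.
\bibitem{Pol} A. R. Polavarapu, Exponential rank bounds for random matrices,
arXiv:2606.25204.
\bibitem{Rog} B. A. Rogozin, An estimate for concentration functions, \emph{Theory Probab.
Appl.} 6 (1961), 94--97.
\bibitem{ST} E. Szemer\'edi and W. T. Trotter, Extremal problems in discrete geometry,
\emph{Combinatorica} 3 (1983), 381--392.
\bibitem{TV} T. Tao and V. Vu, On the singularity probability of random Bernoulli matrices,
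\emph{J. Amer. Math. Soc.} 20 (2007), 603--628.
\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.}
191 (2020), 593--634.
\bibitem{Toth} C. D. T\'oth, The Szemer\'edi--Trotter theorem in the complex plane,
\emph{Combinatorica} 35 (2015), 95--126.
\bibitem{VC} V. N. Vapnik and A. Ya. Chervonenkis, On the uniform convergence of relative
frequencies of events to their probabilities, \emph{Theory Probab. Appl.} 16 (1971),
264--280.
\bibitem{Zahl} J. Zahl, A Szemer\'edi--Trotter type theorem in $\R^4$, \emph{Discrete
Comput. Geom.} 54 (2015), 513--572.
\end{thebibliography}

\section{Appendix}

We prove Lemma \ref{slab} by the double sampling argument of Vapnik and Chervonenkis
\cite{VC}. Let $p$ be the probability to be bounded, and put $t=\lceil r/\gamma\rceil\ge3r$.
Let $Y_1,\ldots,Y_t$ be independent and uniform on $\Omega'$. A \textbf{trace} is a set of
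the form $\{l\le t:Y_l\in\Sigma(w,x_0)\}$ with $w\in E$.

A trace is determined by the signs, in $\{-,0,+\}$, of the $2t$ real affine functions
$w\mapsto\re((Y_l-x_0)\cdot w)\pm u$ on $E\cong\R^{2d}$. Let $F(a,b)$ be the largest
possible number of sign patterns of $a$ affine functions on $\R^b$. A pattern of the first
$a-1$ functions has at most three extensions, and it has more than one only if its region
meets the hyperplane on which the last function vanishes. So
$F(a,b)\le F(a-1,b)+2F(a-1,b-1)$, and by induction $F(a,b)\le(2a+1)^b$. Thus there are
always at most $(4t+1)^{2d}$ traces.

Suppose that $Y_1,\ldots,Y_r$ lie in a set $\Sigma(w,x_0)$ of size at most
$\gamma|\Omega'|$, and choose one such set as a function of these points. The expected
number of the points $Y_{r+1},\ldots,Y_t$ in it is at most $\gamma(t-r)\le r$. By Markov's
inequality, there are at most $2r$ of them with probability at least $1/2$. Hence, with
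probability at least $p/2$, the set $\{1,\ldots,r\}$ is contained in a trace of size at
most $3r$.

The $Y_l$ are exchangeable, so the probability of this last event does not change if
$\{1,\ldots,r\}$ is replaced by an independent uniformly random $r$-element subset of
$\{1,\ldots,t\}$. Conditioning on the $Y_l$ and summing over the traces, we obtain
$$\frac p2\le(4t+1)^{2d}\binom{3r}r\Big/\binom tr
\le(4t+1)^{2d}\Big(\frac{3r}t\Big)^r\le(4t+1)^{2d}(3\gamma)^r.$$
This is the required bound.\qed

\end{document}
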